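\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
{\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}}
{\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\I}{\mathsf{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\title{Classification of half-space Brownian Gibbsian line ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study infinite sequences of ordered random curves on $[0,\infty)$ with the half-space Brownian Gibbs property, the resampling rule that appears at the edge of critical half-space models in the KPZ class. For every real boundary parameter, and with no assumption on growth, we determine all such ensembles. The extreme ones are indexed by the asymptotic slopes of the curves, whose reciprocals have to be cube-summable, together with two further real numbers. Each of them is a limit of explicit finite systems of Brownian motions, and every ensemble is a unique mixture of extreme ones.
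\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{Section1}

\subsection{Introduction}
A sequence of ordered random curves has the {\em Brownian Gibbs property} of Corwin and Hammond \cite{CH14} if each finite piece of it, given the rest, consists of Brownian bridges conditioned not to meet. The property is easily inherited by scaling limits. Dimitrov \cite{D24b} proved that for interlacing geometric walks, on any time interval, tightness at fixed times already gives functional tightness and Brownian Gibbsian limit points. Such a theorem leaves one with the problem of saying what the limit points can be.

On the whole line, Aggarwal and Huang \cite{AH23} showed that a parabolic top curve singles out the Airy line ensemble, up to an affine shift. Without that hypothesis there are many more examples, the Airy wanderer line ensembles of \cite{AFM10,BP08,CH14,D24a,D24b}. They were shown to be extreme Gibbs measures in \cite{D25}, where the description of all extreme points is raised as an open problem.

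The present paper concerns the half-line, which was one of the reasons for allowing general intervals in \cite{D24b}. Building on that work, Dimitrov and Yang \cite{DY25} constructed the half-space Airy line ensembles as limits of Pfaffian Schur processes \cite{BR05,BBCS18}. They found that near the origin the curves are resampled as reverse Brownian motions with alternating drifts. They asked whether this Gibbs property and parabolic decay characterize their ensembles, and suggested that there should be half-space versions of the wanderers. Further work on these objects includes \cite{DS25,DSY26,HY26}. Our goal is to find {\em all} line ensembles with the half-space Brownian Gibbs property.

\subsection{Main result}
Fix $\varpi\in\R$. For $T>0$, $y_1>\dots>y_k$ and functions $f,g$ on $[0,T]$, let $\PP^{T,\vec y,f,g}$ be the law of the curves
$$B_i(t)=y_i+W_i(T-t)+(-1)^i\varpi\,(T-t),\qquad 1\le i\le k,\quad 0\le t\le T,$$
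conditioned on $f>B_1>\dots>B_k>g$. Here the $W_i$ are independent standard Brownian motions. Equivalently, one takes driftless motions and weights their positions $\vec x$ at time $0$ by
$$\B(\vec x)=\exp\Big(\varpi\sum_i(-1)^ix_i\Big),\qquad x_1>x_2>\cdots.$$

\begin{definition}
Let $\G_\varpi$ be the set of laws of random continuous curves $L_1>L_2>\cdots$ on $[0,\infty)$ with the following {\em half-space Brownian Gibbs property}. For all $k$ and $T$, the conditional law of $L_1,\dots,L_k$ on $[0,T]$, given all $L_i(t)$ with $i>k$ or $t\ge T$, is $\PP^{T,\vec y,\infty,L_{k+1}}$ with $y_i=L_i(T)$.
\end{definition}

This is the property in \cite{DY25}, whose parameter is our $\varpi/\sqrt2$. We next introduce finite ensembles, which are Brownian versions of Pfaffian Schur processes. Write $P^z_{t,x}$ for the law of Brownian motion with drift $z$ started from $x$ at time $t$. Let $h\in\R$ and $a_1<\dots<a_N$, with $a_1+\varpi>0$ and $a_1+a_2>0$. We denote by $\W^{\vec a,h}$ the probability measure proportional to
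\begin{equation}\label{EW}
\one\{L_1>\dots>L_N\text{ on }[0,\infty),\ x_N>h\}\;\B(\vec x)\prod_{i=1}^Ne^{-a_ix_i}\,dx_i\,P^{-a_i}_{0,x_i}(dL_i).
\end{equation}

\begin{definition}
Let $\Omega_\varpi$ be the set of triples $\omega=(\gamma,c,\{a_i\}_{i\ge1})$, where $\gamma\ge0$, $c\in\R$ and $-\infty<a_1\le a_2\le\dots\le\infty$, such that
$$a_1+\varpi>0,\qquad a_1+a_2>0,\qquad \sum_{i\ge2}a_i^{-3}<\infty,$$
and such that all $a_i$ are finite if $\gamma=0$. A sequence $(\vec a^{\,N},h_N)$ of parameters as in (\ref{EW}) {\em approximates} $\omega$ if, as $N\to\infty$,
$$a_i^N\to a_i\text{ for all }i,\qquad \sum_{i=2}^N\frac{2}{(a_i^N)^3}\to\gamma+\sum_{i\ge2}\frac2{a_i^3},\qquad h_N+\sum_{i=2}^N\frac2{a_i^N}\to c.$$
\end{definition}

Every $\omega$ has an approximating sequence. If $\gamma=0$, perturb $a_1,\dots,a_N$ to make them distinct. If $\gamma>0$, do this to a slowly growing number of the finite $a_i$, and place the remaining parameters near $(2N/\gamma)^{1/3}$.

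\begin{theorem}\label{Main}
Let $\varpi\in\R$.
\begin{enumerate}
\item[(a)] If $(\vec a^{\,N},h_N)$ approximates $\omega\in\Omega_\varpi$, then $\W^{\vec a^N,h_N}$ converges weakly, for uniform convergence on compact subsets of $\mathbb N\times[0,\infty)$, to a law $\mu_\omega$ that depends only on $\omega$.
\item[(b)] Under $\mu_\omega$ we have $L_i(t)/t\to-a_i$ almost surely as $t\to\infty$, for each $i$.
\item[(c)] The map $\omega\mapsto\mu_\omega$ is a bijection from $\Omega_\varpi$ onto the set of extreme points of $\G_\varpi$.
\item[(d)] Every element of $\G_\varpi$ equals $\int\mu_\omega\,\pi(d\omega)$ for a unique probability measure $\pi$ on $\Omega_\varpi$.
\end{enumerate}
\end{theorem}

\begin{remark}
The parameters are conveniently collected in the function
\begin{equation}\label{EPhi}
\Phi_\omega(z)=e^{cz+\gamma z^3/3}\,\frac{a_1+z}{a_1-z}\prod_{i\ge2}\frac{a_i+z}{a_i-z}\,e^{-2z/a_i},
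\end{equation}
in which factors with $a_i=\infty$ equal $1$. The laws with $\gamma>0$ and $\sum_{i\ge2}1/a_i<\infty$ are the half-space counterparts of the ensembles in \cite{D24a}. The theorem shows that there are others: the series may diverge, and the cubic term may be absent. If $\gamma=0$ and the series converges, then $h_N$ can be kept constant, so that infinitely many curves start above a fixed point of the boundary.
\end{remark}

\begin{remark}
Changing $c$ translates the ensemble vertically. Hence the extreme laws with $L_1(t)/t\to-\infty$ form a one-parameter family up to translation. We expect the ensemble of \cite{DY25} to be the one with $\gamma=2^{-3/2}$ and $c=0$, but we neither prove nor use this identification. The pinned case $\varpi=\infty$ of \cite{DSY26} is not treated here.
\end{remark}

Theorem \ref{Main} has the same shape as the Edrei--Thoma theorem and its relatives, and part (a) is in the spirit of the ergodic method of Vershik and Kerov; see \cite{VK81,OV96}. In our setting the conditional laws involve an unknown rough floor, so there is no formula whose asymptotics one could simply compute. We instead probe an ensemble by placing two further curves, with slopes $z$ and $w$, on top of it. The normalized partition function $F(z,w)$ of these curves is a half-space relative of the Brownian scattering operator of Quastel and Remenik \cite{QR19}.

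The central step is an exact identity, Proposition \ref{PId}, which expresses $F$ as a space-time Laplace transform of the mean density of {\em all} curves. We draw three conclusions from it.
\begin{itemize}
\item Positivity of the density determines the first-order behavior of $F$ near $z+w=0$. The constant $\gamma$ appears as the atom at zero of a positive measure, as in Okounkov's proof of Thoma's theorem \cite{O97}.
\item Comparing an ensemble with the one that has two more curves gives a functional equation, which forces $F(z,w)=\Phi_\omega(z)\Phi_\omega(w)$.
\item The identity survives the addition of a killing potential. Differentiating in the potential shows that the partition functions determine the law.
\end{itemize}
We do not use \cite{AH23}. Our a priori bounds come from log-concavity, which was applied to line ensembles in \cite{W24,HY26}. The separation argument in the proof of Lemma \ref{LClosed} is that of \cite[Lemma 4.1]{D24b}.

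\subsection{Outline}
Section \ref{Section2} collects general properties of Gibbs measures, with proofs in Appendix \ref{AppendixA}. The partition functions are introduced in Section \ref{Section3}, and the main identity is established in Section \ref{Section4}. We compute $F$ for extreme measures in Section \ref{Section5} and prove uniqueness in Section \ref{Section6}. These four sections assume $\varpi\ge0$ and $a_1>0$. Section \ref{Section7} proves Theorem \ref{Main} in that case and then reduces the other cases to it.

\section{Basic definitions and results}\label{Section2}

\subsection{Extreme measures and monotonicity}
Let $\F_n$ be generated by the $L_i(t)$ with $i>n$ or $t\ge n$. We use the following standard facts; see \cite{Dy78} and \cite[Chapter 7]{G11}. A measure $\mu\in\G_\varpi$ is extreme if and only if it is trivial on $\bigcap_n\F_n$. In that case $\mu(\cdot\mid\F_n)\Rightarrow\mu$ almost surely. Every element of $\G_\varpi$ is a unique mixture of extreme ones.

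A {\em floor} is an upper semicontinuous function $g:[0,\infty)\to[-\infty,\infty)$.

\begin{lemma}\label{LMon}
The law $\PP^{T,\vec y,f,g}$ is stochastically increasing in $\vec y$, $f$ and $g$. The same holds for avoiding Brownian bridges and their boundary data. Here $f,g$ are continuous or infinite, and $g$ may also equal $-\infty$ off one point.
\end{lemma}

\subsection{Some properties}
Set
$$X_i(t)=L_i(t)-L_i(0)-\E[L_i(t)-L_i(0)],\qquad m_k(t)=\sum_{i\le k}\E L_i(t).$$
We call a law of ordered curves {\em tame} if it has the following three properties.
\begin{enumerate}
\item[(T1)] Each $L_i(t)$ has a log-concave law.
\item[(T2)] The finite-dimensional marginals of $\{X_i\}$ are dominated in the convex order by those of independent standard Brownian motions.
\item[(T3)] Each $m_k$ is concave, and $m_k(t)-\varpi t\,\one\{k\text{ odd}\}$ is non-increasing.
\end{enumerate}
We will often use that a log-concave variable $Y$ with $\PP(|Y|\le R)\ge1/R$ satisfies $\E e^{\epsilon|Y|}\le2$ for some $\epsilon=\epsilon(R)>0$.

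\begin{lemma}\label{LTame}
Extreme elements of $\G_\varpi$, the laws $\W^{\vec a,h}$, and weak limits of tame laws are tame. Suppose that a tame law satisfies
$$\PP\big(|L_k(0)|\le R\text{ and }L_k(t)\le R-bt\text{ for all }t\big)\ge1/R,$$
and let $b'<b$. Then for some $\epsilon=\epsilon(R,b,b')>0$ we have
$$\E\exp\Big(\epsilon|L_k(0)|+\epsilon\big|\sup_t(L_k(t)+b't)\big|\Big)\le2.$$
\end{lemma}

\begin{lemma}\label{LSlope}
Let $\mu\in\G_\varpi$ be extreme. There are constants $-\infty<a_1\le a_2\le\dots\le\infty$ with $a_1+\varpi>0$ and $a_1+a_2>0$, such that $L_i(t)/t\to-a_i$ almost surely. There is also a constant $h\in[-\infty,\infty)$ such that almost surely
\begin{equation}\label{ELoc}
\lim_nL_n(0)=h\qquad\text{and}\qquad\lim_nL_n(t)=-\infty\text{ for all }t>0.
\end{equation}
\end{lemma}

\begin{lemma}\label{LClosed}
Any weak limit of laws $\W^{\vec a^N,h_N}$ with $N\to\infty$ belongs to $\G_\varpi$.
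\end{lemma}

Finally we recall some algebra. Put
$$\langle p,q\rangle=\iint\operatorname{sgn}(x-y)e^{-\varpi|x-y|}p(x)q(y)\,dx\,dy.$$
For even $n$, the weight $\B(\vec x)$ is the Pfaffian of this kernel, and de Bruijn's formula \cite{dB55} reads
\begin{equation}\label{EdB}
\int_{x_1>\dots>x_n}\B(\vec x)\det[p_i(x_j)]\,d\vec x=\Pf[\langle p_i,p_j\rangle].
\end{equation}
By the Karlin--McGregor formula \cite{KM59}, in its form for distinct drifts and infinite time \cite{BBO05}, the law of $\vec x$ under (\ref{EW}) is $\B(\vec x)\det[e^{-a_ix_j}]d\vec x$. Schur's identity $\Pf\big[\frac{a_j-a_i}{a_j+a_i}\big]=\prod_{i<j}\frac{a_j-a_i}{a_j+a_i}$ then shows that the mass of (\ref{EW}) is
\begin{equation}\label{EMass}
e^{-\varpi h\one\{N\text{ odd}\}}\prod_{i}\frac{e^{-a_ih}}{a_i+\varpi}\prod_{i<j}\frac{a_j-a_i}{a_j+a_i}.
\end{equation}
The case of odd $N$ follows from the even one by letting $a_{N+1}\to\infty$.

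\section{Adding curves to an ensemble}\label{Section3}
In Sections \ref{Section3}--\ref{Section6} we assume $\varpi\ge0$. Given $\delta>0$, set
$$M(t_0)=\sup_{t\ge t_0}(L_1(t)+\delta t),\qquad M=M(0).$$

\begin{definition}
A law $\mu\in\G_\varpi$ is {\em $\delta$-regular} if $\E e^{\delta(|M|+|L_1(0)|)}<\infty$ and (\ref{ELoc}) holds with a non-random $h$. It is {\em regular} if this is so for some $\delta>0$.
\end{definition}

One may always decrease $\delta$. By Lemmas \ref{LTame} and \ref{LSlope}, an extreme law with $a_1>0$ is regular. We write $g_\infty$ for the floor that equals $h$ at time $0$ and $-\infty$ elsewhere.

We also count $\W^{\vec a,h}$ as $\delta$-regular when $a_1\ge4\delta$; the moment condition is clear from (\ref{EW}). For this law we set $L_{N+1}=g_\infty$. Wherever we resample $n$ curves on $[0,n]$ below, one resamples all $N$ curves on $[0,n]$ instead, and nothing else changes.

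Fix a smooth function $V\ge0$ with compact support in $(0,\infty)\times\R$. For a function $f(t,x)$ we write
$$\I(f)=\sum_i\int_0^\infty f(t,L_i(t))\,dt,$$
and $\E_V$ denotes expectation under the probability measure proportional to $e^{-\I(V)}\mu$.

\subsection{Partition functions}
Let $g$ be a floor with $g(t)\le M-\delta t$. For $z>-\delta$ define
$$\phi^g_z(t,x)=e^{zx-z^2t/2}\,E^z_{t,x}\Big[e^{-\int_t^\infty V(s,B(s))ds}\,\one\{B>g\text{ on }[t,\infty)\}\Big].$$
Above $g$ this solves $(\partial_t+\frac12\partial_x^2-V)\phi=0$. We omit $g$ from the notation when $g\equiv-\infty$.

Call $\vec z=(z_1,\dots,z_{2m})$ {\em small} if $0>z_1>\dots>z_{2m}$ and $\sum|z_j|<\delta/20$. For such $\vec z$ and finite $g(0)$, consider the measure
\begin{equation}\label{EAdd}
\one\{B_1>\dots>B_{2m}>g\}\;\B(\vec x)\prod_je^{z_jx_j}\,dx_j\,P^{z_j}_{0,x_j}(dB_j).
\end{equation}
Let $Z^g(\vec z)$ be the integral of $\exp(-\sum_j\int V(t,B_j(t))dt)$ against it. The Karlin--McGregor formula and the bound $\B\le1$ give
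\begin{equation}\label{EZ}
Z^g(\vec z)=\int_{x_1>\dots>x_{2m}}\B(\vec x)\det[\phi^g_{z_i}(0,x_j)]\,d\vec x\le C(\vec z)\,e^{g(0)\sum_jz_j}.
\end{equation}

Let $\mu^{\vec z}$ be the finite, unnormalized measure obtained by sampling from $\mu$ and placing curves on top according to (\ref{EAdd}) with $g=L_1$. Given a path after time $T$, the measure $e^{zx}dx\,P^z_{0,x}$ is on $[0,T]$ proportional to the law of a driftless reverse Brownian motion. Hence $\mu^{\vec z}$ has the Gibbs property. Dropping the avoidance constraints at positive times in (\ref{EAdd}) shows that its normalization is regular, with a smaller $\delta$ and the same $h$.

We need $Z^g(z,w)$ beyond the region where it converges. Put
$$\tilde\phi^g_z(x)=\big(e^{zx}-\phi^g_z(0,x)\big)\one\{x>g(0)\},\qquad r^\pm_z(x)=\frac{e^{zx}}{\varpi\mp z}-\int_0^\infty e^{-\varpi y}\tilde\phi^g_z(x\pm y)\,dy.$$
On $(g(0),\infty)$ we have
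\begin{equation}\label{EODE}
(r_z^\pm)'=\pm\big(\varpi r_z^\pm-\phi^g_z(0,\cdot)\big).
\end{equation}
For small $(z,w)$, equation (\ref{EZ}) says that
\begin{equation}\label{EZ2}
Z^g(z,w)=\int_{g(0)}^\infty\big(r_z^+(x)\phi^g_w(0,x)-r_w^+(x)\phi^g_z(0,x)\big)dx.
\end{equation}

\begin{lemma}\label{LCont}
The function
$$F^g(z,w)=\frac{(z+w)(\varpi-z)(\varpi-w)}{w-z}\,Z^g(z,w)$$
extends to a symmetric holomorphic function on $\{|z|,|w|<\delta/20\}$. It satisfies $F^g(z,-z)=1$ and $|F^g|\le Ce^{\delta(|M|+|g(0)|)/2}$. The bound is uniform when $V$ is replaced by $\lambda V$ with $\lambda\in\mathbb C$, $|\lambda|\le1$.
\end{lemma}

\begin{proof}
Let $\epsilon=\delta/8$ and $|z|\le\epsilon/2$. If $S\ge t$ lies beyond the support of $V$, then
$$\phi_z(t,x)=E^0_{t,x}\big[e^{-\int V}e^{zB(S)-z^2S/2}\big].$$
So $\phi_z$ is holomorphic in $z$, we have $|\phi_z|\le C|e^{zx-z^2t/2}|$, and $e^{zx}-\phi_z(0,x)$ has Gaussian decay. If $\tau$ is the first time that $B\le g$, the strong Markov property gives
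$$\phi_z(0,x)-\phi^g_z(0,x)=E^0_{0,x}\big[e^{-\int_0^\tau V}\phi_z(\tau,B(\tau));\ \tau<\infty\big].$$
After changing the drift to $-\epsilon$, the right side is bounded in modulus by
$$Ce^{-\epsilon x}E^{-\epsilon}_{0,x}\big[e^{(\operatorname{Re}z+\epsilon)B(\tau)+(\epsilon^2+|z|^2)\tau/2};\ \tau<\infty\big]\le Ce^{2\epsilon|M|-\epsilon x},$$
because $B(\tau)\le M-\delta\tau$. Thus $\tilde\phi^g_z$ is holomorphic in $z$ and obeys the same bound.

Now expand (\ref{EZ2}). The terms without $\tilde\phi$ contribute exactly $e^{(z+w)g(0)}$ to $F^g$. The other terms converge absolutely for $|z|,|w|\le\epsilon/2$. Their sum, multiplied by $(\varpi-z)(\varpi-w)$, is holomorphic, antisymmetric and bounded by $Ce^{4\epsilon(|M|+|g(0)|)}$. It is therefore divisible by $w-z$, and the lemma follows.
\end{proof}

From now on $Z^g(z,w)$ denotes the meromorphic extension. For $V=0$ we set
$$Z(\vec z)=\E Z^{L_1}(\vec z),\qquad F(z,w)=\E F^{L_1}(z,w).$$
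Adding curves to (\ref{EW}) gives a measure of the same form. So by (\ref{EMass}), the law $\W^{\vec a,h}$ satisfies
\begin{equation}\label{EProd}
Z(\vec z)=\prod_j\frac{\Phi(z_j)}{\varpi-z_j}\prod_{j<l}\frac{z_l-z_j}{z_l+z_j},\qquad F(z,w)=\Phi(z)\Phi(w),
\end{equation}
with $\Phi(z)=e^{hz}\prod_i\frac{a_i+z}{a_i-z}$.

\subsection{Pfaffian structure}\label{Section3.2}
Let $g_n$ equal $L_{n+1}$ on $[0,n)$ and $L_1$ on $[n,\infty)$. These floors are $\F_n$-measurable and decrease to $g_\infty$. Let $\varphi_i(t,x)$ be the transition density from $(t,x)$ to $(n,L_i(n))$ of Brownian motion killed at rate $V$ and upon hitting $L_{n+1}$. Put
$$\Delta(t,\vec x)=\det[\varphi_i(t,x_j)]_{i,j=1}^n,\qquad \vec L=(L_1,\dots,L_n).$$
Under $\E_V[\,\cdot\mid\F_n]$, the vector $\vec L(0)$ has density proportional to $\B\,\Delta(0,\cdot)$. On $[0,n)$ the process $\vec L$ is a Brownian motion with drift $\nabla\log\Delta$. The Karlin--McGregor formula for $2m+n$ paths gives
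\begin{equation}\label{ERatio}
\E_V[Z^{L_1}(\vec z)\mid\F_n]=\frac{\int\B\,\det[\phi^{g_n}_{z_1},\dots,\phi^{g_n}_{z_{2m}},\varphi_1,\dots,\varphi_n]}{\int\B\,\det[\varphi_1,\dots,\varphi_n]},
\end{equation}
where the functions are taken at time $0$ and the integrals run over ordered points.

\begin{lemma}\label{LPf}
If $\mu$ is extreme and $\delta$-regular, then $Z(\vec z)=\Pf[Z(z_j,z_l)]$ for all small $\vec z$.
\end{lemma}

\begin{proof}
For even $n$, (\ref{EdB}) turns (\ref{ERatio}) into a ratio of Pfaffians. This ratio is the Pfaffian of a Schur complement, whose entries are the same ratios with $m=1$. Let $n\to\infty$ and use backward martingale convergence and tail triviality.
\end{proof}

\section{An identity for the mean density}\label{Section4}
In this section $\mu$ is $\delta$-regular. We always write
$$u=z+w,\qquad v=(z-w)/2.$$

\subsection{A bounded interpolation}
Let $\mathcal H_t$ be generated by $\F_n$ and the path $\vec L$ on $[0,t]$. Write $\vec x^{\,j\to y}$ for $\vec x$ with its $j$-th coordinate replaced by $y$. For $w>-\delta/2$ and $t<n$ define
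$$\Theta^w_n(t,x)=\sum_{j\le n:\ L_j(t)<x}\phi_w^{g_n}(t,L_j(t))\,\frac{\Delta(t,\vec L(t)^{j\to x})}{\Delta(t,\vec L(t))}.$$
We have no control of the individual terms, which alternate in sign. Their sum obeys an inequality of Markov--Stieltjes type.

\begin{lemma}\label{LTheta}
For $x\notin\{L_j(t)\}_{j\le n}$ we have
$$0\le\Theta^w_n(t,x)\le\E_V\big[\phi_w^{g_n}(t,x)-\phi_w^{L_1}(t,x)\mid\mathcal H_t\big]\le e^{wx-w^2t/2}\,\E_V\big[1\wedge e^{-\delta(x-M(t)+\delta t)}\mid\mathcal H_t\big].$$
\end{lemma}

\begin{proof}
Consider the matrix with rows $\phi^{g_n}_w,\varphi_1,\dots,\varphi_n$, evaluated at time $t$ and at the points $x,L_1(t),\dots,L_n(t)$ in decreasing order. Its first row is a positive mixture of killed transition densities with endpoints above $L_1(n)$. So all its minors are non-negative, by the Karlin--McGregor formula.

Write the Laplace expansion along the first row as $d_0-d_1+d_2-\cdots$, with $d_j\ge0$. The Gantmacher--Krein inequalities \cite[Theorem 2.4]{FV23} state that, for a matrix with non-negative minors, every tail $d_k-d_{k+1}+\cdots$ is non-negative. If exactly $k$ of the $L_j(t)$ exceed $x$, then
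$$d_k=\phi_w^{g_n}(t,x)\,\Delta(t,\vec L(t)),\qquad d_{k+1}-d_{k+2}+\cdots=\Theta_n^w(t,x)\,\Delta(t,\vec L(t)).$$
Hence $0\le\Theta^w_n\le\phi_w^{g_n}$. This gives the first two inequalities when $k\ge1$, since then $\phi^{L_1}_w(t,x)=0$. If $k=0$, the full determinant is $\Delta\cdot\E_V[\phi_w^{L_1}(t,x)\mid\mathcal H_t]$, and the second inequality is an equality. The last inequality bounds the probability that a Brownian motion with drift $w$ hits the line $s\mapsto M(t)-\delta s$.
\end{proof}

\subsection{Integration in time}
Call $(z,w)$ {\em admissible} if $w>-\delta/2$ and $0<u<\delta/2$. Set $Q_{z,w}(t,x)=e^{ux+uvt}$.

\begin{lemma}\label{LDyn}
Let $(z,w)$ be admissible.
\begin{enumerate}
\item[(a)] For $t_0\ge0$ we have $\|\I(Q_{z,w}\one_{t\ge t_0})\|_2\le4u^{-2}\|e^{uM(t_0)}\|_2$.
\item[(b)] For $r\ge1$ we have $\|\I(V)\|_r\le Cr^2$.
\item[(c)] Let $\psi$ be continuous on $[0,\infty)\times\R$. Suppose that for $t>0$ it solves $\partial_t\psi=\frac12\partial_x^2\psi-V\psi$ and satisfies $|\psi|+|\partial_x\psi|\le Ce^{zx+z^2t/2}$. Then
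$$\lim_{n\to\infty}\E_V\int\psi(0,x)\Theta_n^w(0,x)\,dx=\E_V\,\I\big(\partial_x(\psi\phi_w)\big).$$
\end{enumerate}
The norms are taken with respect to $\mu$.
\end{lemma}

\begin{proof}
We first prove an identity for finite $n$ and then remove the floor.

\step{1} Let $\psi$ be as in (c), and put $A_t=\int\psi(t,x)\Theta^w_n(t,x)dx$. Set
$$\tilde\varphi_i(t,y)=\phi^{g_n}_w(t,y)\int_y^\infty\psi(t,x)\varphi_i(t,x)\,dx.$$
Then $A_t=(\tilde\Delta/\Delta)(t,\vec L(t))$, where $\tilde\Delta$ is the sum over $i$ of the determinants $\Delta$ with $\varphi_i$ replaced by $\tilde\varphi_i$. The equations for $\psi$, $\varphi_i$ and $\phi_w^{g_n}$ give
$$\big(\partial_t+\tfrac12\partial_y^2-V\big)\tilde\varphi_i=-\partial_y(\psi\phi_w^{g_n})\,\varphi_i.$$
By It\^o's formula, $A_t+\sum_{j\le n}\int_0^t\partial_x(\psi\phi_w^{g_n})(s,L_j(s))ds$ is a local martingale on $[0,n)$.

By admissibility,
\begin{equation}\label{EPot}
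\int Q_{z,w}(t,x)\big(1\wedge e^{-\delta(x-M(t)+\delta t)}\big)dx\le2u^{-1}e^{uM(t)}.
\end{equation}
So Lemma \ref{LTheta} bounds $|A_t|$ by a uniformly integrable martingale. It also gives $A_t\to0$ in $L^1$ as $t\uparrow n$, since $\phi_w^{g_n}-\phi_w^{L_1}\to0$ for $x\ne L_1(n)$. Setting $A_n=0$, we obtain for $t_1\le t_2\le n$
\begin{equation}\label{EMart}
\E_V[A_{t_1}-A_{t_2}\mid\mathcal H_{t_1}]=\E_V\Big[\sum_{j\le n}\int_{t_1}^{t_2}\partial_x(\psi\phi_w^{g_n})(s,L_j(s))\,ds\Bigm|\mathcal H_{t_1}\Big],
\end{equation}
provided the integrand is non-negative or integrable.

\step{2} In this step and the next we use Step 1 with zero potential. Then $\phi_w^{g_n}=e^{wx-w^2t/2}p_n$, where $p_n(t,x)$ is the probability of avoiding $g_n$. This is non-decreasing in $x$. By (\ref{ELoc}) and Dini's theorem, $p_n\uparrow1$ off the set $\Sigma=\{0\}\times(-\infty,h]$.

We recall the Garsia--Neveu inequality \cite[VI.99]{DM82}. If a continuous adapted increasing process with $I_0=0$ satisfies $\E[I_\infty-I_t\mid\mathcal H_t]\le\E[Y\mid\mathcal H_t]$ for all $t$, then $\|I_\infty\|_r\le r\|Y\|_r$.

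For $\psi=e^{zx+z^2t/2}$, the integrand in (\ref{EMart}) is $Q_{z,w}(up_n+\partial_xp_n)$. So (\ref{EPot}) and monotone convergence give (a). Next take $w=0$, and let $\psi(t,\cdot)$ be the distribution function of a centered Gaussian of variance $1+t$. Lemma \ref{LTheta} now allows $Y=|M|+C$, for which $\|Y\|_r\le Cr$. As the function $V$ in (b) is at most $C\partial_x\psi$, we get (b).

\step{3} Define measures on $[0,\infty)\times\R$ by
$$\mathfrak m_n(f)=\E\sum_{j\le n}\int_0^n(f\,\partial_xp_n)(t,L_j(t))\,dt.$$
We claim that
\begin{equation}\label{EDefect}
\mathfrak m_n(Q_{z,w})\to0.
\end{equation}
By Step 2, $\mathfrak m_n(Q_{z\pm\epsilon,w})$ is bounded for small $\epsilon$. Since
$$Q_{z+\epsilon,w}+Q_{z-\epsilon,w}=2\cosh(\epsilon(x+zt))\,e^{\epsilon^2t/2}\,Q_{z,w},$$
it suffices to show that $\mathfrak m_n(K)\to0$ for compact $K$.

Suppose first that $K\cap\Sigma=\emptyset$. Interior gradient estimates for the heat equation give $\sup_K\partial_xp_n\to0$ almost surely. The event $E_n=\{\sup_K\partial_xp_n>\eta\}$ lies in $\F_n$, so (\ref{EMart}) gives
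$$\mathfrak m_n(K)\le\eta\,\E\,\I(\one_K)+C\,\E[\one_{E_n}e^{uM}].$$
Let $n\to\infty$ and then $\eta\to0$.

It remains to treat a neighborhood of $\{0\}\times[-R,h]$ when $h$ is finite. Choose $\psi=e^{-wx+w^2t/2}Q$, where $Q(0,\cdot)$ is smooth with compact support and values in $[0,1]$, equals $1$ on $[-R-1,h+\eta]$, and vanishes above $h+2\eta$. We have $A_0\le2\eta$, because $\Theta_n^w(0,\cdot)$ vanishes below $L_n(0)\ge h$. Also $A_\tau\ge0$ for every $\tau$. Hence (\ref{EMart}) gives
$$\mathfrak m_n(Q\one_{t\le\tau})\le2\eta+\E\,\I(|\partial_xQ|\one_{t\le\tau}).$$
By (a), the right side is at most $3\eta$ for small $\tau$, uniformly in $n$. For small $\tau$ we also have $Q\ge1/2$ on $[0,\tau]\times[-R-1,h+\eta]$. This proves (\ref{EDefect}).

\step{4} We return to general $V$. If $B$ has law $P^w_{t,0}$, then
$$e^{-wx+w^2t/2}\phi_w^{g_n}(t,x)=E\Big[\one\{x>\sup(g_n-B)\}\,e^{-\int V(s,x+B(s))ds}\Big].$$
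Its $x$-derivative is a sum of two terms. The term from the indicator lies between $0$ and $\partial_xp_n$, so its contribution to (\ref{EMart}) tends to zero by (\ref{EDefect}). The term from the exponential is bounded and converges to the corresponding term without a floor. Now (\ref{EMart}) with $t_1=0$ and $t_2=n$, part (a) and dominated convergence give (c).
\end{proof}

\subsection{Integration along the boundary}
Let $O=\bigcup_i(L_{2i}(0),L_{2i-1}(0))$. In the next statement $r_z^\pm$ refer to the floor $g_\infty$. We let $\psi_z$ and $\psi_*$ be the Feynman--Kac solutions of $\partial_t\psi=\frac12\partial_x^2\psi-V\psi$ with initial data $r_z^--r_z^+$ and $e^{-\varpi x}$, respectively.

For $z,w>0$, the expansion of (\ref{EZ2}) defines $Z^{g_\infty}(z,w)$ also when $h=-\infty$, with $e^{uh}=0$. All of these objects are non-random and depend on $\mu$ only through $h$.

\begin{proposition}\label{PId}
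Let $z,w\in(0,\delta/20)\setminus\{\varpi\}$. Then
\begin{equation}\label{EId1}
\E_VZ^{L_1}(z,w)=Z^{g_\infty}(z,w)+\mathsf T(z,w)-\mathsf T(w,z),
\end{equation}
where
$$\mathsf T(z,w)=\E_V\Big[\I\big(\partial_x(\psi_z\phi_w)\big)-\int_O(r_z^++r_z^-)(x)\,\phi_w(0,x)\,dx\Big].$$
In addition,
\begin{equation}\label{EId2}
\E_V\,\I\big(\partial_x(\psi_*\phi_{u+\varpi})\big)=\E_V\int_Oe^{-\varpi x}\phi_{u+\varpi}(0,x)\,dx.
\end{equation}
\end{proposition}

\begin{proof}
\step{1} In this step we work at time $0$, conditionally on $\F_n$, and with the floor $g_n$. Write $p=\phi_z^{g_n}(0,\cdot)$, $q=\phi_w^{g_n}(0,\cdot)$ and $\vec\ell=\vec L(0)$. Extend $\B$ antisymmetrically to unordered points, and set
$$\varsigma(x)=(-1)^{\#\{j:\,\ell_j>x\}},\qquad e_y(x)=\exp\Big(-\varpi\int_y^x\varsigma\Big).$$
Inserting or moving points flips $\varsigma$ on an interval. This gives, for $x>y$ and $\ell_j>y$,
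\begin{equation}\label{EFlip}
\frac{\B(x,y,\vec\ell\,)}{\B(\vec\ell\,)}=\varsigma(x)\varsigma(y)e_y(x),\qquad\frac{\B(\vec\ell^{\,j\to y})}{\B(\vec\ell\,)}=(-1)^j\varsigma(y)e_y(\ell_j).
\end{equation}
The density $\B\Delta$ of $\vec\ell$ is a symmetric function. Exchanging the integration variables $x$ and $\ell_j$ in the definition of $\Theta^w_n$ therefore shows, for $f$ of at most exponential growth, that
\begin{equation}\label{ESwap}
\E_V\int f(x)\Theta_n^w(0,x)\,dx=\E_V\int q(y)\sum_{j:\,\ell_j>y}(-1)^j\varsigma(y)e_y(\ell_j)f(\ell_j)\,dy.
\end{equation}

Suppose first that $(z,w)$ is small, so that both are negative, and that $z,w\ne-\varpi$. By (\ref{ERatio}) and (\ref{EFlip}),
\begin{equation}\label{EZflip}
\E_VZ^{L_1}(z,w)=\E_V\int q(y)\varsigma(y)\int_y^\infty p(x)\varsigma(x)e_y(x)\,dx\,dy-(z\leftrightarrow w).
\end{equation}
Fix $y>g_n(0)$, and consider on $(y,\infty)$ the function
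$$U=-(\one_Or_z^-+\one_{O^c}r_z^+)\,e_y.$$
It vanishes at infinity. By (\ref{EODE}), its derivative is $p\varsigma e_y$ away from the points $\ell_j$. At $\ell_j$ it jumps by $-(-1)^j(r_z^--r_z^+)e_y$. Consequently,
\begin{equation}\label{EParts}
\varsigma(y)\int_y^\infty p\varsigma e_y=r_z^+(y)-\one_O(y)(r_z^++r_z^-)(y)+\sum_{j:\,\ell_j>y}(-1)^j\varsigma(y)e_y(\ell_j)(r_z^--r_z^+)(\ell_j).
\end{equation}
Substituting into (\ref{EZflip}), and using (\ref{EZ2}) and (\ref{ESwap}), we get
\begin{equation}\label{EFinite}
\E_VZ^{L_1}(z,w)-Z^{g_n}(z,w)=\E_V\Big[\int(r_z^--r_z^+)\Theta_n^w(0,\cdot)-\int_O(r_z^++r_z^-)q\Big]-(z\leftrightarrow w).
\end{equation}
Both sides are meromorphic in $|z|,|w|<\delta/20$, by the proof of Lemma \ref{LCont} and the Gaussian decay of the $\varphi_i$. So (\ref{EFinite}) also holds for the positive $z,w$ in the statement.

The derivation of (\ref{EParts}) applies as well with $(p,r^+,r^-)$ replaced by $(0,0,e^{-\varpi x})$. Together with (\ref{ESwap}) this gives
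\begin{equation}\label{EFinite2}
\E_V\int e^{-\varpi x}\Theta_n^{u+\varpi}(0,x)\,dx=\E_V\int_Oe^{-\varpi x}\phi^{g_n}_{u+\varpi}(0,x)\,dx.
\end{equation}

\step{2} We average over $\F_n$ and let $n\to\infty$. Since $z>0$, the bound
$$0\le\tilde\phi_z^{g_n}(x)\le e^{zx}\big(1\wedge Ce^{-\delta(x-|M|)}\big)$$
is integrable on $\R$. Therefore the functions $r_z^\pm$ for $g_n$ converge uniformly to those for $g_\infty$, with errors at most $Ce^{z|M|}$. Similarly $Z^{g_n}\to Z^{g_\infty}$, with $|Z^{g_n}|\le Ce^{u|M|}$. By Lemma \ref{LTheta} and dominated convergence, we may replace $r_z^\pm$ by their limits in (\ref{EFinite}).

The limiting function $r_z^--r_z^+$ is a multiple of $e^{zx}$ plus a bounded Lipschitz function. So Lemma \ref{LDyn}(c), applied to the pairs $(z,w)$ and $(0,w)$, gives (\ref{EId1}). Applied to the pair $(-\varpi,u+\varpi)$, it turns (\ref{EFinite2}) into (\ref{EId2}).
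\end{proof}

Let us write out the case $V=0$. Define a measure on $[0,\infty)$ by
$$\nu_u(d\xi)=\frac{e^{uh}}{2u}\,\delta_0(d\xi)+\sum_i\E e^{uL_i(\xi/u)}\,d\xi.$$
By Lemma \ref{LDyn}(a), it integrates $e^{\delta\xi/2}$ when $u<\delta/2$. Now $\psi_z\phi_w=\frac{2z}{z^2-\varpi^2}Q_{z,w}$ and $r_z^++r_z^-=\frac{-2\varpi}{z^2-\varpi^2}e^{zx}$. Using (\ref{EId2}) to eliminate the integral over $O$ from (\ref{EId1}), we arrive at
\begin{equation}\label{EMain}
F(z,w)=u\int\kappa_{u,v}\,d\nu_u,\qquad\kappa_{u,v}=\frac{k_v-k_{-v}}v,\qquad k_v(\xi)=\frac{\varpi-w}{\varpi+z}\big(ze^{v\xi}+\varpi e^{-(\varpi+u/2)\xi}\big).
\end{equation}
Changing the sign of $v$ exchanges $z$ and $w$. We have $\kappa_{u,v}(0)=2$, so the atom of $\nu_u$ accounts for $F^{g_\infty}=e^{uh}$. By analytic continuation in $v$, (\ref{EMain}) holds whenever $u>0$ and $u,|v|<\delta/40$.

\begin{lemma}\label{LInv}
Let $0<u<2v_0$, and let $\nu$ be a signed measure on $[0,\infty)$ with $\int e^{v_0\xi}d|\nu|<\infty$. If $\int\kappa_{u,v}\,d\nu=0$ for all $v$ in some subinterval of $(-v_0,v_0)$, then $\nu=0$.
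\end{lemma}

\begin{proof}
Put $\hat\nu(v)=\int e^{v\xi}d\nu$ and, with $z=v+u/2$,
$$\Gamma(v)=\frac{z\hat\nu(v)+\varpi\hat\nu(-\varpi-u/2)}{\varpi^2-z^2}.$$
Since $\int k_v\,d\nu=(\varpi-z)(\varpi-w)\Gamma(v)$, the hypothesis says that $\Gamma$ is even on the strip $|\operatorname{Re}v|<v_0$. The numerator vanishes at $z=-\varpi$. So the only possible singularity in $\operatorname{Re}v<v_0$ is a simple pole at $v=\varpi-u/2>-v_0$, and evenness rules it out. Thus $\Gamma$ extends to an even entire function that tends to zero at infinity, whence $\Gamma=0$. Then $z\hat\nu(v)$ is constant, and the constant is zero, as one sees at $z=0$.
\end{proof}

\section{The partition functions of an extreme measure}\label{Section5}
In this section $V=0$. Define an even holomorphic function $G$ by
$$F(u/2+v,u/2-v)=1+uG(v)+O(u^2).$$

\subsection{A positive measure}
Fix a small $v_0>0$, with $v_0<\varpi$ if $\varpi>0$.

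\begin{lemma}\label{LSigma}
Let $\mu$ be $\delta$-regular. For $v\in[v_0/2,v_0]$ and $0<u\le u_0$ we have
\begin{equation}\label{EBd}
u\int\cosh(v_0\xi)\,d\nu_u\le C,\qquad\int(1\wedge\xi)^2\cosh(v_0\xi)\,d\nu_u\le C,
\end{equation}
\begin{equation}\label{EG}
\Big|\int2\cosh(v\xi)\,d\nu_u-\frac1u-G(v)\Big|\le C\sqrt u.
\end{equation}
The constants $u_0,C$ depend only on $\varpi,\delta,v_0$ and a bound for $|F|$.

Consequently, suppose that $\mu^N$ are $\delta$-regular, that $F^N\to F$ uniformly, and that $u_N\to0$. Then $\xi^2\nu^N_{u_N}(d\xi)$ converges weakly to the unique finite measure $\sigma$ on $[0,\infty)$ with $G''(v)=2\int\cosh(v\xi)\,d\sigma$ for small $v$.
\end{lemma}

\begin{proof}
With $e_0=e^{-(\varpi+u/2)\xi}$ we have
$$\kappa_{u,v}(\xi)=2\cosh v\xi+\frac uv\Big(\sinh v\xi-\frac{ze^{v\xi}+\varpi e_0}{\varpi+z}+\frac{we^{-v\xi}+\varpi e_0}{\varpi+w}\Big).$$
The bracket vanishes at $\xi=0$, so
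$$|\kappa_{u,v}(\xi)-2\cosh v\xi|\le Cu(1\wedge\xi)\cosh v\xi.$$
Together with (\ref{EMain}) this gives the first bound in (\ref{EBd}). It also shows that the left side of (\ref{EG}) is at most
$$Cu+Cu\int(1\wedge\xi)\cosh(v_0\xi)\,d\nu_u,$$
which is bounded. Subtracting the cases $v=v_0$ and $v=v_0/2$ gives the second bound in (\ref{EBd}). By the Cauchy--Schwarz inequality the last display is then at most $C\sqrt u$, which is (\ref{EG}).

By (\ref{EBd}), the measures $\xi^2\nu^N_{u_N}$ are relatively compact. By (\ref{EG}), any limit $\sigma$ satisfies
$$G(v)-G(v')=2\int\xi^{-2}(\cosh v\xi-\cosh v'\xi)\,d\sigma$$
for $v,v'\in(v_0/2,v_0)$. Differentiate twice and use the uniqueness of Laplace transforms.
\end{proof}

Note that $G=\Phi_\omega'/\Phi_\omega$ corresponds to
\begin{equation}\label{ESigma}
\sigma=\gamma\,\delta_0+\xi^2\sum_ie^{-a_i\xi}\,d\xi.
\end{equation}

\subsection{Factorization}

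\begin{proposition}\label{PFact}
Let $\mu\in\G_\varpi$ be extreme and $\delta$-regular, with slopes $-a_i$. Then $\sum a_i^{-3}<\infty$, and there are $\gamma\ge0$ and $c\in\R$ such that (\ref{EProd}) holds with $\Phi$ given by (\ref{EPhi}).
\end{proposition}

\begin{proof}
We compute $G$, then its change when two curves are added, and finally $F$.

\step{1} Let $\sigma$ be the limit of $\xi^2\nu_u$ as $u\to0$. By dominated convergence, $\E e^{uL_i(\xi/u)}\to e^{-a_i\xi}$ for $\xi>0$. Fatou's lemma gives $\sum2a_i^{-3}\le\sigma([0,\infty))<\infty$. In particular $a_i\to\infty$.

Fix $0<\xi_1<\xi_2$ and $R>0$, and choose $K$ with $a_K>R$. Let $E$ be the event that $L_K(t)>-Rt$ for some $t\ge\xi_1/u$. By Lemma \ref{LTame}, $\PP(E)\le Ce^{-1/(Cu)}$. Splitting according to $E$, we find
$$\int_{\xi_1}^{\xi_2}\sum_{i\ge K}\E e^{uL_i(\xi/u)}d\xi\le2e^{-R\xi_1/2}\,\nu_{u/2}\big([\xi_1/2,\xi_2/2]\big)+u\,\|\I(e^{ux})\|_2\,\PP(E)^{1/2}.$$
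The last term tends to zero with $u$, by Lemma \ref{LDyn}(a). The first is uniformly small for large $R$, by (\ref{EBd}). Hence $\sigma$ has the form (\ref{ESigma}) with $\gamma=\sigma(\{0\})$. Since $G$ is even, we conclude that $G=\Phi'/\Phi$ for a suitable $c$.

\step{2} Fix a small pair $(z,w)$ and let $\mu^+$ be the normalization of $\mu^{(z,w)}$. Call its two new curves $L_{-1},L_0$, so that the old curves keep their labels. The law of the old curves is absolutely continuous with respect to $\mu$. We claim that
\begin{equation}\label{ESand}
\E e^{uL_{i+2}(t)}\le\E^+e^{uL_i(t)}\ \ (i\ge-1),\qquad\E^+e^{uL_i(t)}\le\E e^{uL_i(t)}\ \ (i\ge1).
\end{equation}
Indeed, under $\mu^+$ the conditional law of $L_{-1},\dots,L_{n-2}$ on $[0,n]$, given everything else, dominates $\mu(\cdot\mid\F_n)$ by Lemma \ref{LMon}. The conditional law of $L_1,\dots,L_n$ has the ceiling $L_0$, and so is dominated by $\mu(\cdot\mid\F_n)$. Since $\mu(\cdot\mid\F_n)\Rightarrow\mu$ also $\mu^+$-almost surely, (\ref{ESand}) follows.

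By (\ref{ESand}), the measure $\nu_u^+-\nu_u$ has a density between $0$ and $\sum_{i=-1}^0\E^+e^{uL_i(\xi/u)}$. The contribution of the curves $i>K$ to this density lies between $0$ and $2\E e^{uL_K(\xi/u)}$. Each old curve has the same slope under both laws, and $a_K\to\infty$. So the density converges to $e^{z\xi}+e^{w\xi}$ as $u\to0$. By (\ref{EG}), with $v_0$ small, and dominated convergence,
\begin{equation}\label{EGplus}
G^+(v)-G(v)=-\frac{2z}{z^2-v^2}-\frac{2w}{w^2-v^2}.
\end{equation}

\step{3} Put $Y(z,w)=\frac{w-z}{w+z}F(z,w)$. Since $Z^+(z_1,z_2)=Z(z_1,z_2,z,w)/Z(z,w)$, Lemma \ref{LPf} gives
$$Y^+(z_1,z_2)=Y(z_1,z_2)-\frac{Y(z_1,z)Y(z_2,w)-Y(z_1,w)Y(z_2,z)}{Y(z,w)}.$$
Continue this analytically and let $(z_1,z_2)\to(v,-v)$. The result is
$$2v\,Y(z,w)\big(G^+(v)-G(v)\big)=Y(v,z)Y(-v,w)-Y(v,w)Y(-v,z).$$
Inserting (\ref{EGplus}) and clearing denominators, we obtain
\begin{equation}\label{EFun}
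\begin{split}
4v(z-w)(zw-v^2)F(z,w)={}&(z-v)^2(w+v)^2F(v,z)F(-v,w)\\
&-(w-v)^2(z+v)^2F(v,w)F(-v,z).
\end{split}
\end{equation}
By analyticity this holds for all $|v|,|z|,|w|<r$, where $r$ is so small that $F$ does not vanish there.

Fix $0<|v|<r$ and let $H(z)=F(v,z)/F(-v,z)$. When $zw=v^2$, both polynomial coefficients on the right of (\ref{EFun}) equal $v^2(z-w)^2$. So $H(z)=H(v^2/z)$ on the annulus $|v|^2/r<|z|<r$. Thus $H$ extends holomorphically to the Riemann sphere, and is constant.

The two products of $F$ in (\ref{EFun}) are therefore equal, and the equation reduces to $F(z,w)=F(v,z)F(-v,w)$. Letting $v\to0$ gives $F(z,w)=F(0,z)F(0,w)$. As $F(z,-z)=1$, the logarithmic derivative of $F(0,\cdot)$ is $G$. By Step 1, $F(0,\cdot)=\Phi$. Lemma \ref{LPf} and Schur's identity now give (\ref{EProd}).
\end{proof}

\section{Partition functions determine the law}\label{Section6}

\begin{proposition}\label{PUniq}
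Let $\mu,\bar\mu\in\G_\varpi$ be $\delta$-regular, with the same $Z(\vec z)$ for all small $\vec z$. Then $\mu=\bar\mu$.
\end{proposition}

\begin{proof}
The two laws have the same $F$. By (\ref{EMain}) and Lemma \ref{LInv} they have the same $\nu_u$, and hence the same $h$. Fix $V$ and write $J=\I(V)$. We prove the following by induction on $r\ge0$.

\smallskip
$(S_r)$ {\em For every small $\vec z$, possibly empty, and every $j<r$, the two measures
$$f\mapsto\int J^j\,\I(f)\,d\mu^{\vec z}\qquad\text{and}\qquad f\mapsto\int J^j\Big(\int_Of(x)\,dx\Big)d\mu^{\vec z}$$
do not change when $\mu$ is replaced by $\bar\mu$.}
\smallskip

Here $J$, $\I$ and $O$ involve all curves, including the added ones. The statement $(S_0)$ is empty. Assume $(S_r)$. Taking $f=V$, and using the hypothesis for $j=0$, we see that
\begin{equation}\label{EMom}
\int J^j\,d\mu^{\vec z}=\int J^j\,d\bar\mu^{\vec z}\qquad\text{for }j\le r\text{ and all small }\vec z.
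\end{equation}

Fix $\vec z$, and apply Proposition \ref{PId} to the normalization of $\mu^{\vec z}$ with the potential $\lambda V$, $\lambda\in[0,1]$. Multiply (\ref{EId1}) and (\ref{EId2}) by $\int e^{-\lambda J}d\mu^{\vec z}$, which makes them linear in $\mu^{\vec z}$. Then differentiate $r$ times at $\lambda=0$. This is legitimate for two reasons. The functions $\phi$, $\psi$, $r^\pm$ and $Z^g$ are holomorphic in $\lambda$, with bounds that are uniform on $|\lambda|\le1$. The resulting terms are integrable by Lemmas \ref{LCont} and \ref{LDyn}(a,b) and the Cauchy--Schwarz inequality.

Subtract the same identities for $\bar\mu$. For negative $z,w$ close to zero we have
$$\int e^{-\lambda J}Z^{L_1}(z,w)\,d\mu^{\vec z}=\int e^{-\lambda J}d\mu^{(z,w,\vec z)},$$
where $L_1$ stands for the top curve of $\mu^{\vec z}$. By (\ref{EMom}) and analytic continuation in $(z,w)$, the left sides of (\ref{EId1}) cancel. The terms with $Z^{g_\infty}$ cancel by (\ref{EMom}). By $(S_r)$, so does every other term in which a derivative falls on $\phi$, $\psi$ or $r^\pm$.

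What is left is the pair of identities for zero potential, without the terms $Z$, integrated against the signed measure $\rho=J^r(\mu^{\vec z}-\bar\mu^{\vec z})$. Exactly as in the derivation of (\ref{EMain}), they give
$$\int\kappa_{u,v}\,d\nu=0,\qquad\text{where }\nu(d\xi)=\Big(\int\sum_ie^{uL_i(\xi/u)}\,d\rho\Big)d\xi,$$
for all sufficiently small $u$ and an interval of $v$. Lemma \ref{LInv} gives $\nu=0$. Then (\ref{EId2}) gives $\int(\int_Oe^{ux}dx)\,d\rho=0$. Inverting the Laplace transforms in $u$ proves $(S_{r+1})$.

It follows that $J\ge0$ has the same moments under $\mu$ and $\bar\mu$. By Lemma \ref{LDyn}(b) we have $\sum_r(\E J^r)^{-1/(2r)}=\infty$. By Carleman's criterion for the Stieltjes moment problem, $J$ has the same law under both. Thus the occupation measure $\I$ on $(0,\infty)\times\R$ has the same Laplace functional under $\mu$ and $\bar\mu$. Since $\I$ determines the ordered curves, $\mu=\bar\mu$.
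\end{proof}

\section{Proof of Theorem \ref{Main}}\label{Section7}
It suffices to prove (a)--(c). Indeed, (a) shows that $\omega\mapsto\mu_\omega$ is a Borel map. An injective Borel map between standard Borel spaces has a Borel inverse, so (d) follows from (c) and the extremal decomposition.

\subsection{The case $\varpi\ge0$ and $a_1>0$}\label{Section7.1}
Let $(\vec a^{\,N},h_N)$ approximate $\omega$, and write $\W^N=\W^{\vec a^N,h_N}$. For large $N$ these laws are $\delta$-regular with a common $\delta$. They satisfy (\ref{EProd}) with functions $\Phi_N$ that converge to $\Phi_\omega$ uniformly on $|z|\le\delta$. All constants below are independent of $N$.

\step{1} We bound the top curve from above. By (\ref{EBd}) with $u=u_0$,
$$\int_0^\infty e^{u_0v_0t}\,\E e^{u_0L_1(t)}dt\le C.$$
So for each $j\ge1$ there is $t_j\in[j-1,j]$ with $\E e^{u_0L_1(t_j)}\le Ce^{-u_0v_0j}$. By (T3), for $t\in[j,j+1]$ we have
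$$L_1(t)\le L_1(t_j)+2\varpi+X_1(t)-X_1(t_j).$$
Use (T2) and the Cauchy--Schwarz inequality, and sum over $j$. After decreasing $\delta$ below $\min(u_0,v_0)/2$, we get
\begin{equation}\label{ETop}
\E e^{\delta M(1)}\le C.
\end{equation}

\step{2} We show that no curve escapes to $-\infty$. Suppose that $m_k(t_0)\to-\infty$ along a subsequence. By (T3) we may assume $t_0\ge1$. By (T1) and (\ref{ETop}), $L_k(t_0)\to-\infty$ in probability. For $t\in[t_0,T]$, (T3) gives
$$kL_k(t)\le\sum_{i\le k}\big(L_i(t_0)+X_i(t)-X_i(t_0)\big)+\varpi T.$$
So $\sup_{[t_0,T]}L_k\to-\infty$ in probability, for every $T$.

When $L_k\le-R$ we have $\sum_{i\ge k}e^{uL_i}\le e^{-uR/2}\sum_ie^{uL_i/2}$. Together with Lemma \ref{LDyn}(a) and (\ref{ETop}), this shows for each small $u$ that
$$\lim_{N\to\infty}\int_{t_0}^{1/u}\sum_{i\ge k}\E e^{uL_i(t)}dt=0.$$
The same then holds with $u=u_N$, if $u_N\to0$ slowly enough. For $\epsilon\le1$ we obtain
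$$\int_{[0,\epsilon)}\xi^2\,d\nu^N_{u_N}\le(u_Nt_0)^2\,\nu^N_{u_N}([0,\infty))+Ck\epsilon^3+o(1).$$
By Lemma \ref{LSigma}, the measure (\ref{ESigma}) satisfies $\sigma([0,\epsilon))\le Ck\epsilon^3$. This is impossible, because $\gamma>0$ or all $a_i$ are finite.

Thus each $m_k(t)$ is bounded below. It is bounded above for $t\ge1$ by (\ref{ETop}). By (T3), the functions $m_k$ are then uniformly bounded and Lipschitz on compact subsets of $[0,\infty)$. Each $L_k(1)$ is bounded in $L^1$, and (T2) controls the increments. Hence $\{\W^N\}$ is tight. By (\ref{ETop}) and Lemma \ref{LTame}, after decreasing $\delta$ once more,
\begin{equation}\label{EUnif}
\E e^{\delta(|M|+|L_1(0)|)}\le C.
\end{equation}

\step{3} Let $\mu$ be a limit point. By Lemma \ref{LClosed} it lies in $\G_\varpi$, and it satisfies (\ref{EUnif}). The map $g\mapsto Z^g(\vec z)$ is continuous under locally uniform convergence of continuous floors lying below a common line $R-\delta t$. So (\ref{EZ}) and (\ref{EUnif}) show that $\mu$ satisfies (\ref{EProd}) with $\Phi=\Phi_\omega$.

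Almost every extreme component of $\mu$ is $\delta$-regular. Let $\Psi$ be the random function that Proposition \ref{PFact} assigns to the component. For small vectors of length $2$ and $4$ we have
$$\E\prod_j\Psi(z_j)=\prod_j\Phi_\omega(z_j).$$
Let two of the four points tend to $z$ and two to $w$. By Fatou's lemma, $\Psi(z)\Psi(w)$ has variance zero. Hence $\Psi=\Phi_\omega$ almost surely. By Proposition \ref{PUniq}, almost all components coincide.

So $\mu$ is extreme, and it is the only regular law with the function $\Phi_\omega$. This proves (a). Part (b) holds because, by Proposition \ref{PFact}, the slopes are read off from the poles of $\Phi_\omega$. The map $\omega\mapsto\mu_\omega$ is injective because $\Phi_\omega$ determines $\omega$.

\step{4} Conversely, let $\mu$ be extreme with $a_1>0$, and let $\omega$ be given by Proposition \ref{PFact}. If $\omega\in\Omega_\varpi$, then $\mu=\mu_\omega$ by Proposition \ref{PUniq}. It remains to exclude the possibility that $\gamma=0$ and only $k<\infty$ of the $a_i$ are finite.

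In that case $\Phi_\omega$ is a limit of the functions of laws (\ref{EW}) with exactly $k$ curves. (For $k=0$ the corresponding measure $\nu_u$ is just the atom.) The bounds (\ref{EBd}) and (\ref{ETop}) apply to these laws. By (\ref{EMain}) and Lemma \ref{LInv}, their measures $\nu_u$ converge to that of $\mu$. Evaluating on the interval $(u,2u)$ gives
$$\int_1^2\sum_{i\ge1}\E_\mu e^{uL_i(t)}dt\le Ck$$
for all small $u$. The left side tends to infinity as $u\to0$, which is a contradiction.

\subsection{The remaining cases}
If $\varpi=0$ then $a_1>0$ automatically. So two cases remain:
$$\text{(I)}\ \ \varpi<0,\qquad\qquad\text{(II)}\ \ \varpi>0\text{ and }a_1\le0.$$
We reduce them to Section \ref{Section7.1} by adding a top curve in case (I) and replacing the top curve in case (II). Let $\varpi'=|\varpi|$. In case (I) put $K_i=L_i$ and $\alpha=a_1$. In case (II) put $K_i=L_{i+1}$ and $\alpha=a_2$. In both cases $\alpha>0$, and we fix $b\in(0,\alpha)$.

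\step{1} Let $\lambda$ be a $\sigma$-finite measure on ensembles $K$ with $K_1(t)/t\to-\alpha$, and let $\beta\in(-\varpi',\alpha)$. Define $\lambda_\beta$ by placing on top a curve with weight
$$\one\{B>K_1\}\,e^{-(\beta+\varpi')x}dx\,P^{-\beta}_{0,x}(dB).$$
With $W$ a standard Brownian motion, the mass of this weight is
\begin{equation}\label{EZeta}
\zeta_\beta(K_1)=\frac1{\beta+\varpi'}\,E\exp\Big(-(\beta+\varpi')\sup_t\big(K_1(t)+\beta t-W(t)\big)\Big).
\end{equation}
If $\lambda$ is invariant under Gibbs resampling with parameter $-\varpi'$, then $\lambda_\beta$ is invariant with parameter $\varpi'$, as in Section \ref{Section3}.

Conversely, every law in $\G_{\varpi'}$ whose first two slopes are $-\beta$ and $-\alpha$ arises in this way. To see this, condition on the lower curves $K$ and on the top curve after time $T$, and let $y$ be the value of the latter at $T$. On $[0,T]$ the top curve is a Brownian bridge from $x$ to $y$, with $x$ weighted by $e^{-\varpi'x+xy/T-x^2/(2T)}dx$, conditioned to avoid $K_1$. Let $T\to\infty$. Then $y/T\to-\beta$. Since $\beta<\alpha$, the probability that the bridge meets $K_1$ after a large fixed time is uniformly small. So the law equals $\lambda_\beta$, where $\lambda$ is its $K$-marginal divided by $\zeta_\beta$. For almost every top path $f$, the restriction of $\lambda$ to $\{K_1<f\}$ has the Gibbs property with ceiling $f$. Translating $f$ to $+\infty$ shows that $\lambda$ has the Gibbs property.

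These correspondences are linear and invertible. They therefore preserve extremality among those of the measures $\lambda$, $\lambda_\beta$ that are finite.

Write $\mu=\lambda$ in case (I) and $\mu=\lambda_{a_1}$ in case (II), and set $\mu'=\lambda_b$. The $K$-marginal of $\mu$ has density $D$ with respect to that of $\mu'$, where $D=1/\zeta_b$ in case (I) and $D=\zeta_{a_1}/\zeta_b$ in case (II). The supremum in (\ref{EZeta}) increases in $\beta$ and is at least $K_1(0)$. Hence
\begin{equation}\label{EDlow}
D\ge C^{-1}e^{\theta K_1(0)}\qquad\text{for some }\theta>0.
\end{equation}
Moreover, for $b'>b$ the density $D$ is bounded away from $0$ and $\infty$ on the set
$$\mathcal E(R,b')=\{|K_1(0)|\le R\text{ and }K_1(t)\le R-b't\text{ for all }t\}.$$

\step{2} We show that $\mu'$ is finite when $\mu$ is extreme. Let $\mathcal K_n$ be generated by the $K_i(t)$ with $i>n$ or $t\ge n$. Since $\zeta_b\le Ce^{C|K_1(0)|}$, the conditional measure $\mu_n'=\mu'(\cdot\mid\mathcal K_n)$ is a well-defined probability measure. We have
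$$\E_\mu[1/D\mid\mathcal K_n]=1/\E_{\mu_n'}[D].$$
By Lemma \ref{LMon}, the top $n-1$ curves under $\mu'_n$ dominate $K_2,\dots,K_n$ under $\mu(\cdot\mid\mathcal K_n)$. Indeed, they have the same drifts, higher endpoints, a higher floor and no ceiling. In particular, $K_1(0)$ under $\mu_n'$ dominates $K_3(0)$ under $\mu(\cdot\mid\mathcal K_n)$, whose law converges almost surely.

By (\ref{EDlow}), $\liminf_n\E_{\mu'_n}[D]>0$. Backward martingale convergence for the truncations of $1/D$ then gives $\E_\mu[1/D]<\infty$.

By Step 1 and Section \ref{Section7.1}, $\mu'$ is therefore a multiple of $\mu_{\omega'}$ for some $\omega'\in\Omega_{\varpi'}$. We write
$$\omega'=(\gamma,\ c+2/a_1,\ (b,a_1,a_2,\dots))\text{ in case (I)},\qquad\omega'=(\gamma,\ c,\ (b,a_2,a_3,\dots))\text{ in case (II)}.$$
This defines $\omega=(\gamma,c,\{a_i\})$, which lies in $\Omega_\varpi$ by Lemma \ref{LSlope}.

\step{3} Now let $\omega\in\Omega_\varpi$ be any parameter of type (I) or (II), with an approximating sequence of laws $\W^N$. Let $\tilde\W^N$ be the laws with boundary parameter $\varpi'$ obtained by adding $b$ to $\vec a^{\,N}$ in case (I), and replacing $a_1^N$ by $b$ in case (II). They approximate $\omega'$, so they converge to $\mu_{\omega'}$.

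The $K$-marginal of $\W^N$ has density $D_N/\rho_N$ with respect to that of $\tilde\W^N$. Here $D_N$ is $D$ with $a_1^N$ in place of $a_1$, and by (\ref{EMass})
$$\rho_N=(b+\varpi')\Phi_N(\varpi')\Phi_N(b)\text{ in case (I)},\qquad\rho_N=\frac{b+\varpi}{a_1^N+\varpi}\cdot\frac{\Psi_N(b)}{\Psi_N(a_1^N)}\text{ in case (II)}.$$
In these formulas $\Phi_N(z)=e^{h_Nz}\prod_i\frac{a_i^N+z}{a_i^N-z}$, and $\Psi_N$ is the same product without the factor $i=1$. The conditions $a_1+\varpi>0$ and $a_1+a_2>0$ ensure that $\rho_N$ has a limit $\rho\in(0,\infty)$.

Under $\tilde\W^N$ the concave functions $m_2$ converge to that of $\mu_{\omega'}$, whose asymptotic slope is $-(b+\alpha)<-2b$. The curve $K_1$ is at most the average of the top two curves. So by (T2) there is $b'>b$ such that $\tilde\W^N(\mathcal E(R,b'))\to1$ as $R\to\infty$, uniformly for large $N$.

It follows that $\W^N(\mathcal E(R,b'))$ is bounded away from zero for some $R$. Lemma \ref{LTame} improves this to $\W^N(\mathcal E(R,b''))\to1$ as $R\to\infty$, uniformly in $N$, for $b<b''<b'$. Thus $D_N$ is uniformly integrable under $\tilde\W^N$. On the sets $\mathcal E(R,b'')$, both (\ref{EZeta}) and the law of the attached curve depend continuously on $(\beta,K_1)$.

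We conclude that $\W^N$ converges to the measure $\mu_\omega$ that corresponds, as in Step 1, to $\mu'=\mu_{\omega'}/\rho$. By Step 1 this is an extreme element of $\G_\varpi$ with slopes $-a_i$, and it determines $\omega$. By Step 2, every extreme law of type (I) or (II) is of this form. This completes the proof of Theorem \ref{Main}. \qed

\begin{appendix}
\section{Proofs of results from Section \ref{Section2}}\label{AppendixA}

\begin{proof}[Proof of Lemma \ref{LMon}]
For bridges this goes back to \cite{CH14}. In general, impose the constraints only on a finite grid of times. Let $p$ and $p'$ be the densities on the grid for the higher and the lower boundary data. The Gaussian factors are log-supermodular and $\B$ is a product. If $x$ and $x'$ satisfy the respective constraints, then so do $x\vee x'$ and $x\wedge x'$. Hence $p(x\vee x')p'(x\wedge x')\ge p(x)p'(x')$, which implies stochastic domination \cite{P74}. Now refine the grid.
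\end{proof}

\begin{proof}[Proof of Lemma \ref{LTame}]
The law $\PP^{T,\vec y,\infty,g}$ is a Gaussian measure conditioned on a convex set. So is (\ref{EW}) after multiplication by $e^{-\epsilon|\vec x|^2}$, and we may let $\epsilon\to0$. Property (T1) then follows from Pr\'ekopa's theorem. Property (T2) follows from Harg\'e's theorem \cite{H04}: a Gaussian measure reweighted by a log-concave function is, after centering, dominated in the convex order by the centered Gaussian measure.

For (T3), resample the top $k$ curves on an interval and condition also on their differences. Their average is then a Brownian bridge conditioned to stay above some function. Given the value of the bridge at one time, the probability of this event is non-decreasing in that value. So conditioning raises the mean, and $m_k$ is concave. The same argument for reverse Brownian motions on $[0,T]$ gives
\begin{equation}\label{EStrict}
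m_k(0)>m_k(T)-\varpi T\,\one\{k\text{ odd}\}.
\end{equation}
The inequality is strict because the probability in question is not constant. This proves (T3).

Weakly convergent log-concave variables converge in all moments, so tameness passes to limits. An extreme law is the limit of its conditional laws given $\F_n$, and is thus tame. The proof of (\ref{EStrict}) then applies to it directly.

For the last assertion, (T1) bounds an exponential moment of $|L_k(0)|$. With (T2) this gives $\operatorname{Var}L_k(t)\le C(1+t)$. By Chebyshev's inequality, $\E L_k(t)\le R-bt+C\sqrt{1+t}$. Setting $\eta=(b-b')/2$, we get
$$L_k(0)\le\sup_t(L_k(t)+b't)\le L_k(0)+C+\sup_t(X_k(t)-\eta t).$$
We conclude using the following consequence of (T2):
\begin{equation}\label{ESup}
\E\exp\Big(\eta\sup_t(\pm X_k(t)-\eta t)\Big)\le2\qquad\text{for all }\eta>0.
\end{equation}
\end{proof}

\begin{proof}[Proof of Lemma \ref{LSlope}]
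By concavity, $m_k(t)/t$ has a limit in $[-\infty,\infty)$. So does $\E L_k(t)/t$: subtract if the limit for $k-1$ is finite, and use the ordering otherwise. By (\ref{ESup}), $X_k(t)/t\to0$ almost surely, so the slopes exist. Concavity and (\ref{EStrict}) with $k=1,2$ give $a_1+\varpi>0$ and $a_1+a_2>0$. The limit of $L_n(0)$ is tail measurable, hence constant.

Fix $t>0$ and suppose that $\inf_nL_n(t)>-\infty$ with positive probability. By (T1), $\E L_n(t)\ge-C$ for all $n$. By (T3), $m_n(0)\ge-Cn$ for even $n$, and so $\E L_n(0)\ge-C$ for all $n$. Resample $n$ curves on $[0,t]$, remove the floor, and lower their endpoints to $L_n(0)$ and $L_n(t)$. By Lemma \ref{LMon}, $\E L_1(t/2)+C$ is at least the mean height at time $t/2$ of the top of $n$ avoiding bridges from $0$ to $0$. The latter grows like $\sqrt n$, a contradiction.

Thus $L_n(t)\to-\infty$ almost surely, and so does $n^{-1}\sum_{i\le n}L_i(t)$. For even $n$ and $s\ge t$, (T3) gives
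$$L_n(s)\le\frac1n\sum_{i\le n}\big(L_i(t)+X_i(s)-X_i(t)\big).$$
By (T2), the averaged increments tend to zero in probability, uniformly on compact sets. As $L_n$ decreases in $n$, (\ref{ELoc}) follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LClosed}]
Fix $k$ and $T,\eta>0$. Choose $R$ such that, for all large $N$, with probability at least $1-\eta$ the top $k+1$ curves lie in $[-R,R]$ on $[0,2T]$. Resample the top $k$ curves as bridges on this interval. Lower both endpoints of the $i$-th curve to $-R-i$, and keep only the value $y=L_{k+1}(T)$ of the floor.

By Lemma \ref{LMon}, $L_k(T)$ dominates a fixed random variable with a continuous positive density, conditioned to exceed $y$. Hence
$$\PP\big(L_k(T)-L_{k+1}(T)<\epsilon\big)\le\eta+C(R)\epsilon.$$
So the limiting curves are almost surely distinct at time $T$.

The law $\PP^{T,\vec y,\infty,g}$ depends continuously on $(\vec y,g)$ when $g$ is continuous and $y_1>\dots>y_k>g(T)$. This is because Brownian paths almost surely do not touch each other, or $g$, without crossing; see \cite[Corollary 2.9]{CH14}. The Gibbs property therefore passes to the limit, and it implies strict ordering on $[0,T]$.
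\end{proof}
\end{appendix}

\end{document}
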